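# Dimension-free Fisher information of log-concave measures: the sharp Bayesian Cramér–Rao bound, and maximal functions below $p=3/2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an isotropic log-concave vector in $\mathbb R^n$, smoothed by Gaussian noise of standard deviation $\varepsilon$, has Fisher information at most $Cn/\varepsilon$. We also prove a version of this bound on subspaces. There are two consequences. First, the van Trees and Efroimovich inequalities hold for every log-concave prior with the sharp leading constant, a dimension-free remainder of optimal order, and no dependence on the Fisher information of the prior. Second, the Hardy–Littlewood maximal operator of an arbitrary symmetric convex body has a dimension-free $L^p$ bound for $p>10/7$. The previous range, due to Bourgain and Carbery in 1986, was $p>3/2$.

## 1. Results

A random vector is *log-concave* if it has a log-concave density, and *isotropic* if it has mean zero and identity covariance. The letter $Z$ denotes an independent standard Gaussian vector. If $Y$ has density $e^{-V}$, set
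$$\mathbf J(Y)=\mathbb E[\nabla V(Y)\nabla V(Y)^T],\qquad \mathcal J(Y)=\operatorname{tr}\mathbf J(Y).$$
We write $|\cdot|$ for Euclidean and Hilbert–Schmidt norms, and $\|\xi\|_2=(\mathbb E|\xi|^2)^{1/2}$. Constants $c,C$ never depend on the dimension or the measure.

**Theorem 1.** There is a universal $C_0$ such that, for every isotropic log-concave $X$ in $\mathbb R^n$ and every $\varepsilon>0$,
$$\mathcal J(X+\varepsilon Z)\le C_0\,n/\varepsilon .$$

The classical bound is $n/\varepsilon^2$. Theorem 1 has the optimal order for all $n$ and $\varepsilon\le1$. Indeed, for the uniform measure on a cube, each coordinate of the score has size of order $1/\varepsilon$ with probability of order $\varepsilon$.

### The Bayesian Cramér–Rao bound

Let $\theta\sim\pi$ have covariance $\Sigma$, and let the observation $\mathsf X$ have density $f(x;\theta)$. Assume that, for almost every $x$, the function $\sqrt{f(x;\cdot)}$ lies in the Sobolev space $H^1(\pi)$, the closure of the Lipschitz functions. Put
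$$\mathsf s=\nabla_\theta\log f(\mathsf X;\theta),\qquad J=\tfrac1n\operatorname{tr}\big(\Sigma\,\mathbb E[\mathsf s\mathsf s^T]\big),\qquad \mathcal N=\frac{e^{2h(\theta|\mathsf X)/n}}{2\pi e\,(\det\Sigma)^{1/n}} .$$

For $\Sigma=I$, Efroimovich's entropic form of the van Trees inequality [14, 16] states that $\mathcal N\ge(J+\mathcal J(\pi)/n)^{-1}$. Its leading constant is sharp. However, it is vacuous when $\mathcal J(\pi)=\infty$, as for uniform priors on convex bodies.

Aras, Lee, Pananjady and Courtade [1] removed $\mathcal J(\pi)$ for log-concave priors. Their theorem and the slicing theorem of Klartag and Lehec [20] together give $\mathcal N\ge c/(1+J)$. This loses a constant factor, however large the sample. See [17] for other bounds with nonsmooth scalar priors. We remove both defects.

**Theorem 2.** There is a universal $C$ such that, for every log-concave prior, every model as above and every estimator $\hat\theta$,
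$$\frac1n\,\mathbb E\big|\Sigma^{-1/2}(\hat\theta-\theta)\big|^2\ \ge\ \mathcal N\ \ge\ \frac1{(\sqrt J+C)^2}.$$

Thus no estimator, biased or not, beats the Cramér–Rao value $1/J$ by more than a factor $1-O(J^{-1/2})$, uniformly in the dimension and the prior.

Both the leading constant and the order of the correction are optimal. Take $\theta$ uniform on an isotropic cube and $\mathsf X=\theta+J^{-1/2}Z$ with $J\ge1$. The Bayes risk per coordinate is then
$$J^{-1}-J^{-2}\mathcal J(\mathsf X)/n\le J^{-1}-cJ^{-3/2}.$$
At $J=0$, Theorem 2 is the slicing theorem.

### Maximal functions

For a centered log-concave $X$, let
$$T_tf(x)=\mathbb Ef(x+tX),\qquad Mf=\sup_{t>0}|T_tf|.$$
When $X$ is uniform on a symmetric convex body, $M$ is the Hardy–Littlewood maximal operator of that body. A long-standing problem asks whether its $L^p$ norm is bounded independently of the body and the dimension for every $p>1$.

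Stein [25] proved this for Euclidean balls, Müller [22] for $\ell_q$ balls with fixed $q<\infty$, and Bourgain [8] for cubes. For general bodies, Bourgain [6] treated $p\ge2$, and Bourgain [7] and Carbery [9] reached $p>3/2$; see the survey [13]. To my knowledge, that range has not been improved since.

**Theorem 3.** For every $p>10/7$ there is $C_p<\infty$ such that
$$\|Mf\|_{L^p(\mathbb R^n)}\le C_p\|f\|_{L^p(\mathbb R^n)}$$
for every $n$ and every centered log-concave $X$ in $\mathbb R^n$. In particular, this holds for all symmetric convex bodies.

The range $1<p\le10/7$ is not settled here.

### Tools

Let $C_P(X)$ be the best constant in $\operatorname{Var}f(X)\le C_P\,\mathbb E|\nabla f(X)|^2$. Our one deep input is the recent solution of the Kannan–Lovász–Simonovits conjecture by Bizeul, Klartag and Lehec [4], Balasubramanian and Kasiviswanathan [2], and Song and Zhang (see [4]).

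> **KLS theorem.** There is a universal $\kappa\ge1$ such that $C_P(X)\le\kappa$ for every isotropic log-concave $X$.

A density $\rho$ is *$t$-strongly log-concave* if $\rho(x)e^{t|x|^2/2}$ is log-concave. In that case $C_P\le1/t$, by the Brascamp–Lieb inequality. We also use that Poincaré constants tensorize and are subadditive under independent sums.

Sections 2 and 3 prove the central estimate, Proposition 5, which contains Theorem 1. Section 4 proves Theorem 2. Section 5 derives an inequality in which nuclear norms replace the dimension, and Section 6 uses it to prove Theorem 3.

## 2. The Gaussian channel

Let $X$ be log-concave and $N$ positive definite. Let $Y=X+N^{1/2}Z$ have density $e^{-V}$, and set
$$H=\nabla^2V,\qquad B=N^{1/2}HN^{1/2}.$$
Then $\mathbf J(Y)=\mathbb EH(Y)$.

**Lemma 4.**

(a) $0\preceq B\preceq I$, and $|\partial_wB|^2\le4\langle Hw,w\rangle$ for all $w$.

(b) For Lipschitz $f$ and every $v$,
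$$|\mathbb E\,\partial_vf(X)|\le\langle\mathbf J(Y)v,v\rangle^{1/2}\big(\|f(X)\|_2+\|N^{1/2}\nabla f(X)\|_2\big).$$

(c) $\frac d{ds}\big|_{s=1}\mathbf J(X+(sN)^{1/2}Z)=-\mathbb E[H(Y)NH(Y)]$.

*Proof.* By a linear change of variables, assume $N=I$. Write $\mathbb E_y$ for expectation given $Y=y$. The conditional law of $X$ is $1$-strongly log-concave. It has mean $y-\nabla V(y)$, covariance $I-H(y)$ and third central moment $-\nabla^3V(y)$. In particular $0\preceq H\preceq I$.

By the Poincaré inequality, the bilinear form $\mathbb E_y\langle\nabla f,\nabla g\rangle-\operatorname{Cov}_y(f,g)$ is positive semidefinite. (Such deficits are used for stability estimates in [10].) Cauchy–Schwarz for this form, with $g=\langle v,\cdot\rangle$, gives
$$\big|\mathbb E_y\partial_vf-\operatorname{Cov}_y(f,\langle v,X\rangle)\big|^2\le\langle H(y)v,v\rangle\,\mathbb E_y|\nabla f|^2.\tag{1}$$

Take $f=\langle Q\xi,\xi\rangle$, where $\xi=X-\mathbb E_yX$ and $Q$ is symmetric. Then (1) yields $\langle\partial_vH,Q\rangle^2\le4\langle Hv,v\rangle|Q|^2$, which proves (a).

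For (b), average (1) over $y$ and use
$$\mathbb E\operatorname{Cov}_Y(f,\langle v,X\rangle)=\mathbb E\big[f(X)\langle v,\nabla V(Y)-Z\rangle\big]=\mathbb E[f(X)\,\partial_vV(Y)].$$

For (c), let $\Sigma_t$ be the covariance of $X$ given $X+t^{-1/2}Z$. Then $\mathbf J(X+t^{-1/2}Z)=tI-t^2\mathbb E\Sigma_t$. So (c) is the standard identity $\frac d{dt}\mathbb E\Sigma_t=-\mathbb E\Sigma_t^2$. ∎

## 3. Fisher information on a subspace

**Proposition 5.** Let $E\subseteq\mathbb R^n$ be a subspace of dimension $m$, and let $X$ be log-concave. Assume that either $X$ is $1$-strongly log-concave, or $E=\mathbb R^n$ and $C_P(X)\le1$. Let $W:\mathbb R^k\to E$ be linear, with $WW^T\preceq\operatorname{Cov}(P_EX)$. For $0<\sigma^2\le\varepsilon\le1$, put $N=\varepsilon^2P_E+\sigma^2P_{E^\perp}$. Then
$$\operatorname{tr}\big(W^T\mathbf J(X+N^{1/2}Z)\,W\big)\le145\,\frac m\varepsilon+4\,\frac k{\sigma^2}.$$

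The ambient dimension does not appear in this bound.

*Proof.* Assume $\mathbb EX=0$, and use the notation of Section 2. We shall show that, for all $\varepsilon,\sigma\in(0,1]$,
$$\|N^{1/2}H(Y)W\|_2\le6\sqrt{m/\varepsilon}+\sqrt{2k}/\sigma.\tag{2}$$

This suffices. Let $\psi(s)=\operatorname{tr}(W^T\mathbf J(X+(sN)^{1/2}Z)W)$. For $1\le s\le1/\varepsilon$ we have $sN\preceq I$. So (2) and Lemma 4(c), applied to $sN$, give
$$-s\psi'(s)\le\frac{72m}{\varepsilon\sqrt s}+\frac{4k}{s\sigma^2}.$$
Also $\psi(1/\varepsilon)\le|W|^2/\varepsilon\le m/\varepsilon$, by Lemma 4(a). Integrating over $s$ proves the proposition.

**Step 1: coupling the conditional laws.** Let $e^{-V_E}$ be the density of $P_EY$. We construct a random Lipschitz map $b:E\to E^\perp$ such that $\iota(a)=a+b(a)$ has the law of $Y$ given $P_EY=a$, and
$$\mathbb E\big\langle\nabla V(\iota(a'))-\nabla V(\iota(a)),\,\iota(a')-\iota(a)\big\rangle=\big\langle\nabla V_E(a')-\nabla V_E(a),\,a'-a\big\rangle,\tag{3}$$
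$$\mathbb E|Db(a)w|^2\le2\langle\nabla^2V_E(a)w,w\rangle\quad\text{for a.e. }a\text{ and all }w\in E.\tag{4}$$
The construction is in the spirit of the parallel coupling of [21].

If $E=\mathbb R^n$, take $b=0$. Otherwise, strong log-concavity gives
$$\tfrac12I\preceq(I+N)^{-1}\preceq H\preceq N^{-1}.$$
Take a single two-sided Brownian motion $\omega$ in $E^\perp$. For each $a\in E$ consider
$$db_t(a)=-P_{E^\perp}\nabla V(a+b_t(a))\,dt+\sqrt2\,d\omega_t .$$
Two solutions with the same $a$ approach each other at rate $e^{-t/2}$. Starting from $0$ at a time tending to $-\infty$ therefore produces jointly stationary solutions. They satisfy
$$|b_t(a)-b_t(a')|\le2\|N^{-1}\|_{\rm op}|a-a'|,$$
and $b_t(a)$ has density proportional to $e^{-V(a+\cdot)}$. Put $b=b_0$.

The noise cancels in $b_t(a')-b_t(a)$. Hence the $E^\perp$ part of the left side of (3) equals $-\frac12\frac d{dt}\mathbb E|b_t(a')-b_t(a)|^2$, which vanishes by stationarity. The $E$ part equals the right side of (3), because $\mathbb E\,P_E\nabla V(\iota(a))=\nabla V_E(a)$. This proves (3).

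The left side of (3) is at least $\frac12\mathbb E|b(a')-b(a)|^2$. Letting $a'\to a$ and applying Fatou's lemma gives (4).

**Step 2: short segments.** Let $a,a'$ be independent copies of $P_EY$, independent of $b$. Realize $Y=\iota(a)$, and set
$$\delta=\iota(a')-Y,\qquad Y_u=Y+u\delta .$$
We have $\mathbb E\langle\nabla V_E(a),a\rangle=m$ and $\mathbb E\nabla V_E(a)=0$. Averaging (3) therefore gives
$$\mathbb E\int_0^1\langle H(Y_u)\delta,\delta\rangle\,du=2m.$$
Define
$$G=N^{1/2}\big(\nabla V(Y_\varepsilon)-\nabla V(Y)\big),\qquad \tilde B=B(Y_\varepsilon)-B(Y).$$
Write each as an integral over $u\in[0,\varepsilon]$. Cauchy–Schwarz, the inequality $HNH\preceq H$ and Lemma 4(a) yield
$$\mathbb E|G|^2\le2\varepsilon m,\qquad\mathbb E|\tilde B|^2\le8\varepsilon m.\tag{5}$$

**Step 3: a Stein kernel on $E$.** Let $A=\operatorname{Cov}(a')\succeq WW^T$, and note that $C_P(a')\le2$. As in [11], for $v\in E$ solve $-L\chi_v=\langle v,\cdot\rangle$ by Lax–Milgram, where $L=\Delta-\langle\nabla V_E,\nabla\rangle$. Then
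$$\mathbb E\nabla\chi_v=Av,\qquad\mathbb E|\nabla\chi_v|^2\le2\langle Av,v\rangle,\qquad\mathbb E\langle\nabla^2V_E\nabla\chi_v,\nabla\chi_v\rangle\le\langle Av,v\rangle .$$
The first identity comes from testing against linear functions, and the second bound from the Poincaré inequality. The third is the integrated Bochner inequality. It holds on the domain of $L$ because $C_c^\infty$ is a core.

Let $v_1,\dots,v_k$ be the columns of $A^{-1}W$. Put $\zeta=(\langle v_i,a'\rangle)_{i\le k}$, and let $\Xi$ be the matrix with columns $\nabla\chi_{v_i}(a')$. Since $W^TA^{-1}W\preceq I$,
$$\mathbb E\zeta\zeta^T\preceq I,\qquad\mathbb E\Xi=W,\qquad\mathbb E\Xi^T\Xi\preceq2I,\qquad\mathbb E\operatorname{tr}\big(\Xi^T\nabla^2V_E(a')\,\Xi\big)\le k.\tag{6}$$

**Step 4: integration by parts.** Let $\mathbb E'$ denote expectation over $a'$ alone. Since $G$ is Lipschitz in $a'$,
$$\mathbb E'[G\zeta^T]=\mathbb E'[(D_{a'}G)\,\Xi]=\varepsilon\,\mathbb E'\Big[B(Y_\varepsilon)\big(\varepsilon^{-1}\Xi+\sigma^{-1}Db(a')\,\Xi\big)\Big].$$
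The matrix $B(Y)$ does not depend on $a'$, and $\varepsilon^{-1}BW=N^{1/2}HW$. Therefore
$$N^{1/2}H(Y)W=\varepsilon^{-1}\mathbb E'[G\zeta^T]-\varepsilon^{-1}\mathbb E'[\tilde B\,\Xi]-\sigma^{-1}\mathbb E'[B(Y_\varepsilon)Db(a')\,\Xi].$$
Applying Cauchy–Schwarz to each row, with (6), gives
$$|\mathbb E'[G\zeta^T]|^2\le\mathbb E'|G|^2,\qquad|\mathbb E'[\tilde B\,\Xi]|^2\le2\,\mathbb E'|\tilde B|^2 .$$
By (4) and (6), $\mathbb E|Db(a')\Xi|^2\le2k$. Using (5) and $0\preceq B\preceq I$, the three terms have $\|\cdot\|_2$ norms at most $\sqrt{2m/\varepsilon}$, $4\sqrt{m/\varepsilon}$ and $\sqrt{2k}/\sigma$. This proves (2). ∎

Step 2 is related to the convexity argument of Cover and Zhang [12]. Applying a spectral gap to the score is familiar from work on entropy jumps [3].

*Proof of Theorem 1.* For $\varepsilon\le\sqrt\kappa$, apply Proposition 5 to $X/\sqrt\kappa$. Take $E=\mathbb R^n$, $W=I/\sqrt\kappa$, noise level $\varepsilon/\sqrt\kappa$ and $\sigma^2=\varepsilon/\sqrt\kappa$. This gives $\mathcal J(X+\varepsilon Z)\le149\sqrt\kappa\,n/\varepsilon$. For larger $\varepsilon$, use the bound $n/\varepsilon^2$. ∎

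## 4. Proof of Theorem 2

The first inequality is the maximum-entropy property of Gaussians. For the second, we may assume that $J<\infty$ and, by affine invariance, that $\theta$ is isotropic. The score $\mathsf s$ has conditional mean zero given $\theta$.

**A bounded weight.** Let $Y=\theta+\varepsilon Z$ have density $e^{-V}$. The law of $\theta$ given $Y=y$ is $\varepsilon^{-2}$-strongly log-concave. By [15, Corollary 2.4], it has a Stein kernel bounded by $\varepsilon^2$. That is, there is a matrix field $\tau_y$ with $\|\tau_y\|_{\rm op}\le\varepsilon^2$ and
$$\mathbb E_y[\tau_y\nabla\phi]=\mathbb E_y[\phi\,(\theta-\mathbb E_y\theta)]$$
for Lipschitz $\phi$. One choice, measurable in $y$, is $\int_0^\infty\nabla Q^y_t(\mathrm{id})\,dt$, where $Q_t^y$ is the Langevin semigroup of this conditional law.

Put
$$U(\theta)=\varepsilon^{-2}\mathbb E[\tau_Y(\theta)\mid\theta],\qquad w(\theta)=\mathbb E[\nabla V(Y)\mid\theta].$$
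Since $\theta-\mathbb E[\theta|Y]=\varepsilon^2\nabla V(Y)-\varepsilon Z$, we obtain
$$\mathbb E[U\nabla\phi(\theta)]=\mathbb E[w\,\phi(\theta)].\tag{7}$$
Moreover, $\mathbb E_y\tau_y$ is the conditional covariance of $\theta$. Theorem 1 therefore gives
$$\|U\|_{\rm op}\le1,\qquad\mathbb E|w|^2\le\frac{C_0n}\varepsilon,\qquad\mathbb E\operatorname{tr}U=n-\varepsilon^2\mathcal J(Y)\ge n(1-C_0\varepsilon).$$

**The risk.** We use $U$ as the weight in the van Trees argument [16]. Let $\hat\theta$ have finite risk. Apply the $i$th coordinate of (7) to $\phi=(\theta_i-\hat\theta_i(x))f(x;\theta)$. This is justified by cutting off the first factor and approximating $\sqrt f$ in $H^1(\pi)$. Summing over $i$ and integrating over $x$ gives
$$\mathbb E\operatorname{tr}U=\mathbb E\langle\theta-\hat\theta,\ w-U\mathsf s\rangle .$$
Since $\mathbb E[\mathsf s|\theta]=0$, we have $\mathbb E|w-U\mathsf s|^2\le n(C_0/\varepsilon+J)$. Take $\varepsilon=(\sqrt J+2C_0)^{-1}$ and $C_1=3C_0$. By Cauchy–Schwarz,
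$$\frac1n\mathbb E|\theta-\hat\theta|^2\ge\frac{(1-C_0\varepsilon)^2}{J+C_0/\varepsilon}\ge\frac1{(\sqrt J+C_1)^2}.\tag{8}$$
With $x=\sqrt J/C_0$, the last step is the inequality $(x+2)^2(x^2+x+2)\le(x+1)^2(x+3)^2$.

**The entropy.** Let $r(s)$ be the Bayes risk for estimating $\theta$ from $(\mathsf X,\sqrt s\,\theta+Z)$. This experiment has information $J+s$, so (8) gives $r(s)\ge n(\sqrt{J+s}+C_1)^{-2}$. Apply the I-MMSE representation of entropy [18] conditionally on $\mathsf X$:
$$\log\mathcal N=\int_0^\infty\Big(\frac{r(s)}n-\frac1{1+s}\Big)ds\ \ge\ -2\log(\sqrt J+C_1)-\frac{2C_1}{\sqrt J+C_1}.$$
Since $e^u\le1+(e-1)u$ on $[0,1]$, the right side is at least $-2\log(\sqrt J+eC_1)$. ∎

## 5. An inequality in nuclear norms

From now on, $X$ is isotropic and log-concave. To use Proposition 5, we condition on a weak Gaussian observation of $X$. The next lemma shows that this leaves the covariance on any fixed subspace almost nondegenerate.

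**Lemma 6.** Let $j\ge1$ and $t=(4\kappa j)^{-2}$. For a subspace $E$ of dimension $m$, let $A=\operatorname{Cov}(P_EX\mid tX+\sqrt tZ)$, viewed as an operator on $E$. Then
$$\mathbb E\operatorname{tr}A^{-j}\le C_jm .$$

*Proof.* Given $tX+\sqrt tZ=y$, the law of $X$ is its original law tilted by $e^{\langle y,x\rangle-t|x|^2/2}$. Let $\Sigma(y)\preceq I/t$ be its covariance, and let $\xi$ be the centered vector. Then $\partial_i\Sigma=\mathbb E_y[\xi_i\,\xi\xi^T]$.

*A derivative bound.* Let $\tilde\xi=\Sigma^{-1/2}\xi$ and $Q(v)=\mathbb E_y[\langle\tilde\xi,v\rangle\tilde\xi\tilde\xi^T]$. The KLS theorem, applied to quadratic forms in $\tilde\xi$, gives $|Q(v)|^2\le4\kappa|v|^2$.

Put $K_i=A^{-1/2}(\partial_iA)A^{-1/2}$ and $O=A^{-1/2}P_E\Sigma^{1/2}$, so that $OO^T=I_E$. For $v\in E$,
$$\sum_i|K_iv|^2=|O\,Q(O^Tv)\,\Sigma^{1/2}|^2\le\frac{4\kappa}t|v|^2 .$$
Let $\Theta=\log A$. In an eigenbasis of $A$, with eigenvalues $\lambda_a$,
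$$(\partial_i\Theta)_{ab}=\frac{x/2}{\sinh(x/2)}(K_i)_{ab},\qquad x=\log(\lambda_a/\lambda_b).$$
The factor here is the characteristic function of a logistic law. Hence $\partial_i\Theta$ is an average of the unitary conjugates $A^{\mathrm is}K_iA^{-\mathrm is}$, $s\in\mathbb R$. By Jensen's inequality,
$$\sum_i(\partial_i\Theta)^2\preceq\frac{4\kappa}tI.\tag{9}$$

*Concentration.* Take an independent copy $(X',Z')$ of $(X,Z)$. Let $\Theta_0,\Theta_1,\Theta_2$ be the values of $\Theta$ at $tX+\sqrt tZ$, $tX+\sqrt tZ'$ and $tX'+\sqrt tZ'$, respectively.

We use two standard facts. The Maurey–Pisier inequality [23] states that $\mathbb E\Psi(F(Z')-F(Z))\le\mathbb E\Psi(\frac\pi2DF(Z)Z')$ for convex $\Psi$. For symmetric matrices $Q_i$, one has $\mathbb E\operatorname{tr}\exp(\sum Z_iQ_i)\le\operatorname{tr}\exp(\frac12\sum Q_i^2)$ [26]. Together with (9), they give
$$\mathbb E\operatorname{tr}e^{2j(\Theta_1-\Theta_0)}\le m\,e^{2\pi^2\kappa j^2}.$$

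For $\Gamma=j(\Theta_2-\Theta_1)$ we use a symmetrization from [19]. Fix $Z'$. The matrix $\Gamma$ changes sign when $X$ and $X'$ are exchanged, so $\mathbb E\sinh\Gamma=0$. By (9), its partial derivatives in $(X,X')$ satisfy
$$\sum(\partial\Gamma)^2\preceq8\kappa j^2t\,I=\frac I{2\kappa}.$$
The squared divided difference of $\sinh$ at $(a,b)$ is at most $\frac12(\cosh^2a+\cosh^2b)$. The Poincaré inequality, applied to each entry of $\sinh\Gamma$, therefore gives
$$\mathbb E\operatorname{tr}\sinh^2\Gamma\le\tfrac12\,\mathbb E\operatorname{tr}\cosh^2\Gamma .$$
Both sides are finite. Indeed, $2\|\Gamma\|_{\rm op}$ is $\sqrt{2/\kappa}$-Lipschitz, and $e^g$ is integrable whenever $g$ has Lipschitz constant less than $2/\sqrt\kappa$ [5]. It follows that $\mathbb E\operatorname{tr}\cosh^2\Gamma\le2m$, and so $\mathbb E\operatorname{tr}e^{2\Gamma}\le8m$.

The function $\operatorname{tr}\exp$ is convex, and $\Theta_2$ is independent of $\Theta_0$. Hence
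$$\mathbb E\operatorname{tr}e^{j(\mathbb E\Theta_0-\Theta_0)}\le\mathbb E\operatorname{tr}e^{j(\Theta_2-\Theta_0)}\le C_jm .$$

*The mean.* It remains to show that $\mathbb E\Theta_0\succeq-C_jI$. The observation $tX+\sqrt tZ$ has Poincaré constant at most $\kappa t^2+t\le2t$, and the conditional mean of $X$ has Jacobian $\Sigma$. So for a unit vector $v\in E$,
$$1=\operatorname{Var}\langle X,v\rangle\le\mathbb E\langle\Sigma v,v\rangle+2t\,\mathbb E|\Sigma v|^2\le3\,\mathbb E\langle Av,v\rangle .$$
Suppose $(\mathbb E\Theta_0)v=-\ell v$ with $\ell>\log6$. By (9) and the Poincaré inequality, $\mathbb E|(\Theta_0+\ell)v|^2\le8\kappa$. Splitting the spectrum of $A$ at $1/6$ gives
$$\frac13\le\frac16+\frac{8\kappa}{t(\ell-\log6)^2}.$$
Thus $\ell\le C_j$. ∎

**Lemma 7.** Let $e_1,\dots,e_k$ be orthonormal vectors in a subspace $E$ of dimension $m$, and let $F:\mathbb R^n\to\mathbb R^k$ be Lipschitz. For $j\ge1$ and $0<\varepsilon\le1$, with all functions evaluated at $X$,
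$$\Big|\sum_{i\le k}\mathbb E\,\partial_{e_i}F_i\Big|\le C_j\,\varepsilon^{-1/(2j)}\Big(\sqrt{m/\varepsilon}\,\|F\|_2+\sqrt{m\varepsilon}\,\|DF\|_2+\sqrt k\,\|DF\,P_{E^\perp}\|_2\Big).$$

*Proof.* Condition on the observation in Lemma 6. The conditional law is $t$-strongly log-concave. After rescaling by $\sqrt t$, Proposition 5 applies to it, with constants depending on $j$.

Let $\eta=\varepsilon^{1/j}$, and let $\Pi$ be the spectral projection of $A$ onto $[\eta,\infty)$. The matrix $W$ with columns $\sqrt\eta\,\Pi e_i$ satisfies $WW^T\preceq A$. Apply Proposition 5 with $\sigma^2=\varepsilon k/m$, then Lemma 4(b) and Cauchy–Schwarz in $i$. This bounds $|\sum_i\mathbb E\,\partial_{\Pi e_i}F_i|$ by the stated expression under each conditional law. By Jensen's inequality, the bound also holds after averaging.

The projection $P_E-\Pi$ has rank at most $\eta^j\operatorname{tr}A^{-j}$. By Lemma 6, the remaining terms satisfy
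$$\Big|\sum_i\mathbb E\,\partial_{(P_E-\Pi)e_i}F_i\Big|\le(C_jm\varepsilon)^{1/2}\|DF\|_2 .\qquad∎$$

For a random vector or matrix $Q$ with $n$ rows, define the nuclear norm
$$\|Q\|_*=\operatorname{tr}\big((\mathbb EQQ^T)^{1/2}\big).$$

**Theorem 8.** For $0<\gamma<1/4$, $R\ge1$ and every Schwartz function $\Phi$,
$$|\mathbb E\Delta\Phi(X)|\le C_\gamma R^{-\gamma}\big(\|\nabla^2\Phi(X)\|_*+R\,\|\nabla\Phi(X)\|_*\big).$$

*Proof.* Let
$$\Lambda=\big(\mathbb E(\nabla^2\Phi)^2+R^2\,\mathbb E\nabla\Phi\nabla\Phi^T\big)^{1/2}.$$
The trace of the square root is subadditive, so $\operatorname{tr}\Lambda\le\|\nabla^2\Phi\|_*+R\|\nabla\Phi\|_*$. Work in an eigenbasis of $\Lambda$, with eigenvalues $d_1\ge d_2\ge\cdots$, and set $d_i=0$ for $i>n$.

Below, $k$ and $k'$ run over the powers of two $1,2,4,\dots$, so that $\sum_kkd_k\le2\operatorname{tr}\Lambda$. Fix a power of two $L\ge2$ comparable to $\sqrt R$.

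For each $k\le n$, let $F=(\partial_i\Phi)_{k\le i<2k,\ i\le n}$. Let $E$ be spanned by the first $\min(Lk,n)$ basis vectors. Then
$$\|DF\|_2^2+R^2\|F\|_2^2\le kd_k^2 .$$
Because the Hessian is symmetric, we also have
$$\|DF\,P_{E^\perp}\|_2\le\Big(\sum_{i>Lk}d_i^2\Big)^{1/2}\le\sum_{k'\ge Lk}\sqrt{k'}\,d_{k'} .$$
Apply Lemma 7 with $\varepsilon=1/R$ and sum over $k$:
$$\begin{aligned}|\mathbb E\Delta\Phi|&\le C_jR^{1/(2j)}\Big(\sqrt{L/R}\,\sum_kkd_k+\sum_{k'}\sqrt{k'}\,d_{k'}\sum_{k\le k'/L}\sqrt k\Big)\\&\le C_jR^{1/(2j)}\big(\sqrt{L/R}+L^{-1/2}\big)\operatorname{tr}\Lambda .\end{aligned}$$
The last bracket is at most $CR^{-1/4}$. Choose $j$ large. ∎

## 6. Proof of Theorem 3

A linear change of variables preserves the norm of $M$, so we may assume that $X$ is isotropic. It suffices to treat Schwartz functions and, by interpolation with $L^\infty$, exponents in $(10/7,2)$. In this section constants may depend on the exponents. Write
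$$T_t'=\partial_tT_t,\qquad S_j=e^{4^j\Delta}-e^{4^{j+1}\Delta}.$$

We use three standard dimension-free facts.

**(i)** For $1<p<\infty$, the operators $\sup_s|e^{s\Delta}f|$ and $(\sum_j|S_jf|^2)^{1/2}$ are bounded on $L^p$ [24].

**(ii)** For $1<p<\infty$ and $l=1,2$, we have $\|\nabla^le^{s\Delta}f\|_{L^p}\le Cs^{-l/2}\|f\|_{L^p}$. Indeed, Gaussian integration by parts and Hölder's inequality give the pointwise bound $|\nabla^le^{s\Delta}f|\le Cs^{-l/2}(e^{s\Delta}|f|^p)^{1/p}$.

**(iii)** The characteristic function $\varphi$ of $X$ satisfies
$$|\varphi(\xi)|\le C/|\xi|,\qquad|1-\varphi(\xi)|\le|\xi|,\qquad|\langle\xi,\nabla\varphi(\xi)\rangle|\le C.$$
These are Bourgain's estimates [6]. Symmetry is not needed: if $\rho$ is an isotropic log-concave density on $\mathbb R$, then $\rho(u)$ and $u\rho(u)$ have total variation at most $C$.

### Step 1: decay that persists as $p\to1$

We claim that, for $1<p\le2$, $0<\gamma<1/4$, $R=2^j\ge2$ and $1\le t\le2$,
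$$\|T_tS_{-j}\|_{p\to p}+R^{-1}\|T'_tS_{-j}\|_{p\to p}\le CR^{-\gamma}.\tag{10}$$

Let $q$ be the exponent conjugate to $p$. First consider a random matrix of the form
$$Q=\int a(y+X)\,c(y,X)^T\,dy,$$
where $a$ takes values in $\mathbb R^n$. Put $\beta=(\mathbb EQQ^T)^{-1/2}Q$, using the pseudoinverse. Then $\mathbb E\beta\beta^T\preceq I$. Since $p\le2$, it follows that $\mathbb E|\beta^Tv|^p\le|v|^p$ for every fixed $v$. Hölder's inequality and the translation invariance of Lebesgue measure give
$$\|Q\|_*=\mathbb E\int\big\langle\beta^Ta(y+X),\,c(y,X)\big\rangle\,dy\le\|a\|_{L^p}\Big(\mathbb E\int|c(y,X)|^q\,dy\Big)^{1/q}.\tag{11}$$

Now take Schwartz functions with $\|f\|_{L^p}=\|g_0\|_{L^q}=1$, and let $s$ be comparable to $R^{-2}$. Set $u=e^{s\Delta/2}f$ and $g=e^{s\Delta/2}g_0$, and define
$$\Phi(x)=\int u(y+x)g(y)\,dy,\qquad\Psi(x)=\langle x,\nabla\Phi(x)\rangle .$$
Then
$$\langle g_0,T_1\Delta e^{s\Delta}f\rangle=\mathbb E\Delta\Phi(X),\qquad\langle g_0,T_1'\Delta e^{s\Delta}f\rangle=\mathbb E\Delta(\Psi-2\Phi)(X).$$
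Evaluated at $X$, each of $\nabla\Phi,\ \nabla^2\Phi,\ \nabla\Psi,\ \nabla^2\Psi$ has the form $Q$ with $a=\nabla u$. The corresponding functions $c$ are
$$g,\qquad-\nabla g,\qquad g-\langle\nabla g,X\rangle,\qquad(\nabla^2g)X-2\nabla g .$$
By Borell's lemma and isotropy, $\mathbb E|KX|^q\le C|K|^q$ for every fixed matrix $K$. Hence (11) and (ii) bound the four nuclear norms by $CR$, $CR^2$, $CR^2$ and $CR^3$, respectively. Theorem 8 now gives
$$\|T_1\Delta e^{s\Delta}\|_{p\to p}\le CR^{2-\gamma},\qquad\|T_1'\Delta e^{s\Delta}\|_{p\to p}\le CR^{3-\gamma}.$$
Since $S_{-j}=-\int_{R^{-2}}^{4R^{-2}}\Delta e^{s\Delta}\,ds$, this proves (10) for $t=1$. A dilation gives it for $1\le t\le2$.

### Step 2: the local maximal function

Fix $10/7<r<2$. By (iii), estimate (10) holds on $L^2$ with $\gamma$ replaced by $1$. Interpolating between $L^p$ and $L^2$ gives (10) on $L^r$ with the exponent
$$\alpha=(1-\vartheta)\gamma+\vartheta,\qquad\text{where }\ \frac1r=\frac{1-\vartheta}p+\frac\vartheta2 .$$
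As $p\downarrow1$ and $\gamma\uparrow1/4$, this exponent tends to $\frac74-\frac3{2r}$. That limit exceeds $1/r$ precisely when $r>10/7$. So we may fix $\alpha>1/r$.

Apply the inequality $\sup_{[1,2]}|\phi|^r\le|\phi(1)|^r+r\int_1^2|\phi|^{r-1}|\phi'|$ to $\phi(t)=T_tS_{-j}f(x)$. Hölder's inequality gives
$$\Big\|\sup_{1\le t\le2}|T_tS_{-j}f|\Big\|_{L^r}\le C2^{j(1/r-\alpha)}\|f\|_{L^r},$$
which is summable over $j\ge1$.

The remaining part of $f$ is $e^\Delta f$. Since $\mathbb E|\langle X,v\rangle|^r\le|v|^r$, we have
$$\|T_t'e^\Delta f\|_{L^r}\le\|\nabla e^\Delta f\|_{L^r}\le C\|f\|_{L^r}.$$
Altogether,
$$\Big\|\sup_{1\le t\le2}|T_tf|\Big\|_{L^r}\le C\|f\|_{L^r}.\tag{12}$$

### Step 3: all scales

This step is Carbery's almost-orthogonality argument [9], included for completeness. Let $10/7<r<p<2$, and put $\mathcal M=\|M\|_{p\to p}\ge1$. This norm is finite by the classical maximal theorem, because the density of $X$ has an exponentially decaying radial majorant.

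For $j,k\in\mathbb Z$ define
$$M_kf=\sup_{2^k\le t\le2^{k+1}}|T_tf-e^{4^k\Delta}f|,\qquad G_jf=\Big(\sum_k(M_kS_{k+j}f)^2\Big)^{1/2}.$$
Then
$$Mf\le\sup_s|e^{s\Delta}f|+\sum_jG_jf.\tag{13}$$

*The $L^2$ bound.* Put $\mu(x)=\min(x,1/x)$. For $t\in[2^k,2^{k+1}]$, fact (iii) bounds the multiplier of $T_t-e^{4^k\Delta}$ by $C\mu(2^k|\xi|)$, and that of $tT_t'$ by $C$. The multiplier of $S_{k+j}$ is at most $C\mu(2^{k+j}|\xi|)^2$. Also $\mu(x)\mu(2^jx)\le2^{-|j|}$ and $\sum_k\mu(2^kx)^2\le C$. On the interval $[2^k,2^{k+1}]$ we have
$$\sup|\phi|^2\le|\phi(2^k)|^2+\int\big(2^{|j|}|\phi|^2+2^{-|j|}|t\phi'|^2\big)\frac{dt}t .$$
Plancherel's theorem therefore gives $\|G_j\|_{2\to2}\le C2^{-|j|/2}$.

*The bootstrap.* Consider the map $(g_k)\mapsto(M_kg_k)$. By (12) and dilation, it has norm at most $C$ on $L^r(\ell^r)$. By positivity and (i), it has norm at most $C\mathcal M$ on $L^p(\ell^\infty)$. Linearize the suprema and interpolate, with weight $r/2$ on the first space. The map then has norm at most $C\mathcal M^{1-r/2}$ on $L^{p_1}(\ell^2)$, for some $p_1\in(r,p)$.

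By (i), it follows that $\|G_j\|_{p_1\to p_1}\le C\mathcal M^{1-r/2}$. Interpolating with the $L^2$ bound yields
$$\|G_j\|_{p\to p}\le C2^{-c|j|}\mathcal M^{1-r/2}.$$
Now (13) gives $\mathcal M\le C+C\mathcal M^{1-r/2}$, and hence $\mathcal M\le C_p$. ∎
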